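\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\BU}{\boldsymbol{U}}
\newcommand{\Bn}{\boldsymbol{n}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-uniqueness for the Leray problem]{Non-uniqueness and symmetry breaking for the Leray problem in two-dimensional channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
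We show that solutions of the Leray problem for the steady Navier-Stokes system need not be unique. For every sufficiently large flux, and for no-slip, Navier, or full slip boundary conditions, there are smooth, simply connected planar channels with straight outlets which carry arbitrarily many steady flows, all converging exponentially to the same shear flow. There is no external force and the walls are at rest. The solutions come from a symmetry-breaking pitchfork bifurcation, so the result also establishes the Coanda effect in these channels. The key step is to prove that two spatial eigenvalues of the Jeffery-Hamel flow in a narrow wedge collide near the onset of backflow.
\end{abstract}

\maketitle

\section{Introduction}
The steady motion of a viscous incompressible fluid through a channel $\Omega\subset\R^2$ is governed by the Navier-Stokes system
\begin{equation}\label{NS}
-\Delta\Bu+\Bu\cdot\nabla\Bu+\nabla p=0,\qquad \operatorname{div}\Bu=0\qquad\text{in }\Omega .
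\end{equation}
On the walls we impose
\begin{equation}\label{BC}
\Bu\cdot\Bn=0,\qquad(\Bn\cdot\boldsymbol D(\Bu)+\alpha\Bu)\cdot\boldsymbol\tau=0\qquad\text{on }\partial\Omega,
\end{equation}
where $\boldsymbol D(\Bu)$ is the symmetric part of $\nabla\Bu$, $\Bn$ and $\boldsymbol\tau$ are the outer normal and the tangent, and $\alpha\in[0,\infty]$ is a constant. The case $\alpha=0$ is full slip, and $\alpha=\infty$ means the no-slip condition $\Bu=0$. All channels in this paper have the form
\begin{equation}\label{Omega}
\Omega=\{(x_1,x_2):|x_2|<f(x_1)\},\qquad 0<f\in C^\infty(\R),\qquad f=1\ \text{ for large }|x_1|.
\end{equation}
The Leray problem with flux $\Phi$ consists in solving \eqref{NS}--\eqref{BC} with
\begin{equation}\label{far}
\Bu\to\BU=\frac{3\Phi}{2}\,\frac{1+\alpha(1-x_2^2)}{3+2\alpha}\,\boldsymbol e_1\qquad\text{as }|x_1|\to\infty .
\end{equation}
For $\alpha=\infty$, $\BU=\frac34\Phi(1-x_2^2)\boldsymbol e_1$ is the Poiseuille flow.

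For no-slip walls and small flux, existence and uniqueness go back to Amick \cite{A} and to Ladyzhenskaya and Solonnikov \cite{LS}; see also \cite[Chapter XIII]{Ga}. Solutions with any flux were constructed in \cite{LS}, without information on \eqref{far} or on uniqueness. For full slip, Mucha \cite{Mu} solved the problem with any flux when one wall is straight. Sha, Wang, and Xie \cite{SWX} removed this restriction and proved uniqueness for small flux. Li, Pan, and Yang \cite{LPY} treated the Navier condition in a range of fluxes which grows as $\alpha$ decreases.

The uniqueness results available at large flux concern straight domains. Rabier \cite{Ra} proved that the linearization at the plane Poiseuille flow is invertible in the symmetric class. Galdi, Gazzola, Korobkov, Ren, and Sperone \cite{GGKRS}, developing an idea of McLeod, proved this without symmetry and deduced local uniqueness for every flux. In a circular pipe, bounded axisymmetric flows without backflow are Hagen-Poiseuille flows \cite{SWX2}.

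In distorted channels, experiments and computations indicate that uniqueness fails. Behind a symmetric expansion the stream attaches to one of the two walls \cite{SD,FMC}, which is often called the Coanda effect. Its relation to the radial Jeffery-Hamel flows was studied by formal and numerical methods in \cite{SD,BDZ,Tu,HHH}. In particular, Haines, Hewitt, and Hazel \cite{HHH} computed a sequence of pitchfork bifurcations in truncated wedges. The classical rigorous examples of non-uniqueness use a body force or nonzero boundary velocities (see \cite{Ga}). We know of no earlier proof of non-uniqueness or of symmetry breaking for the planar Leray problem, for any value of $\alpha$.

Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\Phi_0$ with the following property. For every $\Phi\ge\Phi_0$, $\alpha\in[0,\infty]$, and $N\in\mathbb N$, there is a channel \eqref{Omega} with $\|f'\|_{L^\infty}\le10/\Phi$ in which the problem \eqref{NS}, \eqref{BC}, \eqref{far} has at least $N$ distinct solutions $\Bu\in C^\infty(\overline\Omega)$. Each of them satisfies, for some $c,C>0$ and all large $T$,
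\begin{equation}\label{decay}
\|\Bu-\BU\|_{H^1(\Omega\cap\{|x_1|>T\})}\le Ce^{-cT}.
\end{equation}
\end{theorem}

The mirror image of $\Bu$ is the field $(u_1,-u_2)(x_1,-x_2)$, and $\Bu$ is called symmetric if it equals its mirror image. Theorem \ref{main} is derived from a bifurcation theorem.

\begin{theorem}\label{coanda}
Let $\Phi\ge\Phi_0$ and $\alpha\in[0,\infty]$. There are a smooth family of channels $\Omega_\mu$ of the form \eqref{Omega}, with $\|f'\|_{L^\infty}\le10/\Phi$, and symmetric solutions $\Bu_\mu$ of \eqref{NS}, \eqref{BC}, \eqref{decay} in $\Omega_\mu$, which undergo a pitchfork bifurcation at some $\mu_0$. That is, for small $|t|$ there is a smooth curve of solutions $\Bu^t$ in $\Omega_{\mu(t)}$ such that
\[
\mu(0)=\mu_0,\qquad \Bu^0=\Bu_{\mu_0},\qquad \mu(-t)=\mu(t),
\]
$\Bu^{-t}$ is the mirror image of $\Bu^t$, and $\Bu^t$ is not symmetric for $t\ne0$.
\end{theorem}

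\begin{remark}
These channels belong to the class considered in \cite{SWX}. Thus, although the existence theorem there holds for every flux, the smallness assumption in the uniqueness theorem cannot be dropped. The same is true of the uniqueness theorems for no-slip walls.
\end{remark}

\begin{remark}
Our channels depend on $\Phi$, are very long, and have very narrow throats. The constant $\Phi_0$ is obtained by compactness. We do not decide whether the no-slip problem is solvable in every channel for every flux.
\end{remark}

\begin{remark}
Several ideas are borrowed. The approximation of slowly varying channel flows by Jeffery-Hamel flows in conformal coordinates is due to Fraenkel \cite{Fr}. The spatial eigenvalue problem is the one studied in \cite{BDZ}, and the interaction between core and wall layers behind Lemma \ref{high} is that of Smith's formal theory \cite{Sm}. That colliding spatial eigenvalues should produce a global mode is a familiar principle \cite{HM}. The generation of friction by roughness of critical size is known from \cite{CLS}. Everything needed from these sources is proved below. The main new ingredient is Proposition \ref{wedge}, whose proof uses no numerical computation.
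\end{remark}

Section 2 transforms the problem to a strip and collects three lemmas. The eigenvalue collision is proved in Section 3. In Section 4 we build a channel containing a long, almost critical wedge, and analyze the linearization at its symmetric flow. For $\alpha<\infty$ this uses additional wall friction, which is replaced by a small corrugation in Section 5. The two theorems are proved in Section 6.

\section{Preliminaries}
Let $S=\R\times(-1,1)$, with coordinates $(s,y)$ and outer normal $\nu$. We describe a channel by its wall angle $a\in C_c^\infty(\R)$, where $|a|<\pi/2$ and $\int a=0$. Put $\bar\rho(s)=\int_{-\infty}^sa$, and define $\rho,\theta$ by their Fourier transforms in $s$,
\begin{equation}\label{rho}
\hat\rho=\frac{\xi\cosh\xi y}{\sinh\xi}\,\hat{\bar\rho},\qquad \hat\theta=\frac{\sinh\xi y}{\sinh\xi}\,\hat a .
\end{equation}
Then $\rho+i\theta$ is holomorphic in $s+iy$ and decays exponentially with all derivatives, and
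\begin{equation}\label{rhoest}
\theta(s,\pm1)=\pm a(s),\qquad\partial_\nu\rho=-a',\qquad\|\rho-\bar\rho\|_{H^m(S)}\le C_m\|a'\|_{H^m(\R)} .
\end{equation}
Let $Z'=e^{\rho+i\theta}$, $Z(0)=0$. Since $\Re Z'>0$ and $S$ is convex, $Z$ is injective. Since $Z'\to1$ at both ends, $Z(S)$ is a channel of the form \eqref{Omega}, and its upper wall has slope $\tan a$.

Set $h=2/\Phi$ and $\Bu=h^{-1}(\partial_{x_2}\psi,-\partial_{x_1}\psi)$. In the coordinates $(s,y)$ the vorticity equation reads $\Delta\omega=h^{-1}(\psi_y\omega_s-\psi_s\omega_y)$, where $\omega=e^{-2\rho}\Delta\psi$. The curvature of the walls is $e^{-\rho}\partial_\nu\rho$, so the boundary conditions are
\[
\psi(s,\pm1)=\pm1,\qquad\Delta\psi+(\Gamma-2\partial_\nu\rho)\psi_\nu=0\quad\text{on }\partial S,\qquad\Gamma=2\alpha e^\rho .
\]
Here $\psi_\nu=\partial_\nu\psi$, and $\Gamma=\infty$ means $\psi_\nu=0$. Let $X=H^2(S)\cap H_0^1(S)$ if $\alpha<\infty$, and $X=H_0^2(S)$ if $\alpha=\infty$. Testing with $e^{2\rho}\eta$, $\eta\in X$, gives the equation $\cF(\psi)=0$, where
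\begin{equation}\label{F}
\begin{aligned}
\langle\cF(\psi),\eta\rangle={}&\int_S\Delta\psi\,\big\{\Delta\eta+4\nabla\rho\cdot\nabla\eta+4|\nabla\rho|^2\eta+h^{-1}(\psi_y,-\psi_s)\cdot(\nabla\eta+2\eta\nabla\rho)\big\}\\
&+\int_{\partial S}(\Gamma-2\partial_\nu\rho)\psi_\nu\eta_\nu .
\end{aligned}
\end{equation}
The boundary integral is absent if $\alpha=\infty$. We shall also use \eqref{F} with other functions $\Gamma$. Let $\Psi_\infty(y)=h\int_0^y\BU\cdot\boldsymbol e_1$. Then $\varphi\mapsto\cF(\Psi_\infty+\varphi)$ is a continuous quadratic polynomial from $X$ to $X'$. It commutes with the reflection $\varphi(s,y)\mapsto-\varphi(s,-y)$. The words odd and even always refer to $y$, so symmetric flows have odd stream functions.

A wedge of half-angle $a=h\beta$ corresponds to constant $\nabla\rho=(a,0)$. If $\Gamma$ is constant as well, the symmetric Jeffery-Hamel flows are $\psi=\int_0^yU$, where $U$ is even and
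\begin{equation}\label{JH}
U'''+4h^2\beta^2U'+2\beta UU'=0,\qquad U(1)+\Gamma^{-1}U'(1)=0,\qquad\int_0^1U=1 .
\end{equation}
For $\Gamma=0$ the boundary condition means $U'(1)=0$. The linearization at this flow acts on $e^{ks}g(y)$ through the operator
\begin{equation}\label{P}
\begin{aligned}
P(k;a)g={}&\big(\partial_y^2+(k-2a)^2\big)(\partial_y^2+k^2)g\\
&-(\lambda-2\beta)U(g''+k^2g)+\lambda U''g+2\beta U'g',\qquad k=h\lambda,
\end{aligned}
\end{equation}
with $g=g'\pm\Gamma^{-1}g''=0$ at $y=\pm1$. We regard $P$ as a map $Y\to Y'$, where $Y=H^2\cap H_0^1(-1,1)$, or $Y=H_0^2(-1,1)$ if $\Gamma=\infty$. It is Fredholm of index zero. For fixed $h$, bounded $\kappa,a,U$, and large $|\xi|$,
\begin{equation}\label{coercive}
\Re\langle P(\kappa+i\xi;a)g,\bar g\rangle\ge c\big(\|g''\|_{L^2}^2+\xi^4\|g\|_{L^2}^2\big),
\end{equation}
uniformly in $\Gamma\ge0$. By Plancherel's theorem, $P(\kappa+\partial_s;a):X\to X'$ is therefore invertible if $P(\kappa+i\xi;a)$ is injective for all $\xi\in\R$. This also holds for each parity separately.

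For $a=0$ one has $U=3(2+\Gamma(1-y^2))/(6+2\Gamma)$. The next proof uses McLeod's multiplier, as in \cite{GGKRS}.

\begin{lemma}\label{pois}
For all $h>0$, $\Gamma\in[0,\infty]$, and $\xi\in\R$, the operator $P(i\xi;0)$ is injective.
\end{lemma}
\begin{proof}
Let $Pg=0$. The function $\sigma=g/U$ is smooth and $\sigma(\pm1)=0$. As $U''$ is constant, the real part of $\int Pg\,\bar\sigma=0$ is
\[
\int_{-1}^1U\big(|\sigma''|^2+2\xi^2|\sigma'|^2+\xi^4|\sigma|^2\big)-U''\big(2|\sigma'|^2+\xi^2|\sigma|^2\big)\,dy+\Big[U'|\sigma'|^2-\Re g''\bar\sigma'\Big]_{-1}^1=0 .
\]
At $y=\pm1$ one has $g''=U'\sigma'$ if $\Gamma<\infty$, and $g''=2U'\sigma'$ if $\Gamma=\infty$. So the bracket is nonnegative. Since $U''\le0$, we get $\sigma''=0$ and hence $\sigma=0$.
\end{proof}

We call $L:X\to X'$ \emph{local with bound $M$} if
\[
\langle L\varphi,\eta\rangle=\sum_{|i|,|j|\le2}\int_Sc_{ij}\,\partial^i\varphi\,\partial^j\eta+\int_{\partial S}c_0\,\varphi_\nu\eta_\nu,\qquad|c_{ij}|,|c_0|\le M.
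\]

\begin{lemma}\label{glue}
Let $T\ge1$, and let $L$ and $L_j$, $j\in\mathbb Z$, be local with bound $M$. Assume that $\|L_j^{-1}\|\le N$, and that the coefficients of $L$ and $L_j$ differ by at most $\vartheta$ for $|s-jT|\le T$. If $N(\vartheta+M/T)$ is less than a universal constant, then $L$ is invertible and $\|L^{-1}\|\le CN$. The same holds on the odd and even subspaces.
\end{lemma}
\begin{proof}
Take $\chi_j(s)$ supported in $|s-jT|\le T$ with $\sum\chi_j^2=1$ and $|\chi_j'|+|\chi_j''|\le C/T$. Since the supports have bounded overlap,
\[
\|\varphi\|_X^2\le C\sum\|\chi_j\varphi\|_X^2\le CN^2\sum\|L_j\chi_j\varphi\|_{X'}^2\le CN^2\big(\|L\varphi\|_{X'}^2+(\vartheta+M/T)^2\|\varphi\|_X^2\big).
\]
The last term is absorbed. The same estimate holds for the adjoint.
\end{proof}

\begin{lemma}\label{reg}
Let $\Gamma=2\alpha e^\rho$, $\varphi\in X$, and $\cF(\Psi_\infty+\varphi)=0$. Then $\varphi$ is smooth and decays exponentially with all derivatives, and $\Bu$ solves \eqref{NS}, \eqref{BC}, \eqref{decay}.
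\end{lemma}
\begin{proof}
Write the equation as $P(\partial_s;0)\varphi+L'\varphi=-\cF(\Psi_\infty)$, where $P$ is taken with $\Gamma=2\alpha$. The operator $L'$ contains the terms involving $\rho$ and the quadratic term, in which $\Delta\varphi\in L^2$ is viewed as a coefficient. On functions supported in $|s|\ge T$, the norm of $L'$ is $o(1)$ as $T\to\infty$. The right side decays exponentially.

Let $\chi(s)$ vanish for $|s|\le T$ and equal $1$ for $|s|\ge T+1$. Let $\Theta(s)\le\kappa|s|$ be bounded, with $|\Theta'|+|\Theta''|\le\kappa$ and $\kappa$ small. Lemma \ref{pois} gives
\[
\|e^\Theta\chi\varphi\|_X\le C_T+(C\kappa+o(1))\|e^\Theta\chi\varphi\|_X .
\]
This bounds $e^\Theta\chi\varphi$ independently of $\sup\Theta$, so $\varphi$ decays exponentially in $H^2$. Standard local elliptic estimates up to the boundary give the assertion on higher derivatives. The pressure exists because $\Omega$ is simply connected.
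\end{proof}

\section{Jeffery-Hamel flows in narrow wedges}
We study \eqref{JH} and \eqref{P} for small $h$, treating $\lambda,\beta,h^2$, and $\Gamma^{-1}$ as independent parameters. In Lemmas \ref{odd}--\ref{m} we take $\Gamma=\infty$. Put $\beta_*=3\pi/2$.

\begin{lemma}\label{profile}
For $h=0$, $\Gamma=\infty$, and $0\le\beta\le\beta_*$, problem \eqref{JH} has a solution $V=V_\beta$ with $V''(0)<0$ and $V'<0$ on $(0,1)$. One has $V'(1)<0$ for $\beta<\beta_*$, whereas at $\beta=\beta_*$
\begin{equation}\label{marginal}
V'^2=\tfrac23\beta_*V\big(V(0)^2-V^2\big),\qquad V'(1)=0,\qquad V''(1)>0,\qquad\partial_\beta V'(1)>0 .
\end{equation}
These solutions extend to a family $U$ which is analytic in $(\beta,h^2,\Gamma^{-1})$ near $[0,\beta_*]\times\{0\}\times\{0\}$.
\end{lemma}
\begin{proof}
\emph{Step 1. Existence.} For $r\in[0,1]$ let $q_r(v)=(1-v)(1-r+rv+rv^2)$, and solve $v''=\frac12q_r'(v)$, $v(0)=1$, $v'(0)=0$. Then $v'^2=q_r(v)$ and $v'''=-3rvv'$. The function $v$ decreases to zero at $l=\int_0^1q_r^{-1/2}$, which is continuous in $r$ because $q_r\ge v(1-v)$. The multiple $V$ of $v(ly)$ with $\int_0^1V=1$ solves \eqref{JH} with
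\[
\beta(r)=\frac{3r}2\int_0^1\frac{dv}{\sqrt{q_r}}\int_0^1\frac{v\,dv}{\sqrt{q_r}},\qquad\beta(1)=\tfrac38B(\tfrac14,\tfrac12)B(\tfrac34,\tfrac12)=\beta_* .
\]
Since $q_1=v-v^3$, the first three relations in \eqref{marginal} follow.

\emph{Step 2. Nondegeneracy.} An element $w$ of the kernel of the linearization of \eqref{JH} satisfies
\[
w''+2\beta Vw=c,\qquad w'(0)=w(1)=\int_0^1w=0
\]
for some constant $c$. Let $C_0$ be the constant $V''+\beta V^2$. The function $z=2V+yV'$ satisfies $z''+2\beta Vz=4C_0$ and $\int_0^1z=1$. Testing with $z$ gives $c=w'(1)V'(1)$. Multiplying by $V'$ and integrating from $y$ to $1$ then gives
\[
w'V'-wV''=c(V+1).
\]
If $c=0$, then $w(0)=0$, so $w=0$. Otherwise normalize $c=1$. Then $w(0)>0$, and $w'<0$ at every zero of $w$ in $(0,1]$. Hence $y=1$ is the only zero, contradicting $\int_0^1w=0$.

So the implicit function theorem applies along the curve. Different $r$ give different values of $V'(1)^2/(V(0)V''(0))=-2(1-r)/(1+r)$. By local uniqueness, $\beta(r)$ is locally injective, hence increasing. This yields the analytic family.

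\emph{Step 3. Transversality.} At $\beta_*$ we have $\partial_\beta V'(1)\ge0$. Suppose equality holds, and put $w=\partial_\beta V+V/\beta$. Then $w''+2\beta Vw$ is constant and $w(1)=w'(1)=0$. As $C_0>0$, $w$ is a multiple of $2V+(y-1)V'$. The latter function has nonzero derivative at $0$, so $w=0$. This contradicts $\int_0^1w=1/\beta$.
\end{proof}

We first treat odd perturbations, by an energy argument of the kind used for Poiseuille flow in \cite{Ra}.

\begin{lemma}\label{odd}
Fix $b_0>0$. If $h$ is small and $0\le\beta\le\beta_*+b_0h^2$, then $P(i\xi;a)$ is injective on odd functions for all $\xi\in\R$.
\end{lemma}
\begin{proof}
For $\xi=0$ this follows from Step 2 above by continuity. Let $\xi\ne0$, $Pg=0$, and $\tilde U=U+4\beta h^2$. Write $g=yw$. Dividing the imaginary part of $\int_0^1Pg\,\bar g$ by $\xi/h$ gives
\[
0=\int_0^1\tilde U(|g'|^2+\xi^2|g|^2)+\tfrac12U''|g|^2=\int_0^1\tilde U(y^2|w'|^2+\xi^2|g|^2)+\Big(\frac{U''}2-\frac{U'}y\Big)|g|^2 .
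\]
For $\beta$ away from $\beta_*$ one has $U\ge0$. For $\beta$ near $\beta_*$ one has $U'(1)\le Ch^2$ and $U''\ge c$ near $y=1$, so $U\ge-Ch^4$. Thus $\tilde U\ge0$.

Next, $V'''\ge0$ on $[0,1]$, so $V''/2-V'/y\ge-V'/(2y)$. The right side is positive except at $(y,\beta)=(1,\beta_*)$, where the left side equals $V''(1)/2>0$. By compactness $U''/2-U'/y>0$ for small $h$. Hence $g=0$.
\end{proof}

We turn to even perturbations. For $h=0$ one has $Pg=(T_\lambda g)'$, where
\begin{equation}\label{T}
\begin{gathered}
T_\lambda g:=g'''-(\lambda-2\beta)Vg'+\lambda V'g=(\cA-\lambda)(Vg'-V'g),\\
\cA K:=\Big(\frac{K'}V\Big)'+\Big(\frac{V''}{V^2}+2\beta\Big)K .
\end{gathered}
\end{equation}
In particular $T_\lambda V=0$. At $\beta=\beta_*$ the function $V$ satisfies both boundary conditions, so every $\lambda$ is an eigenvalue of the limit problem. The terms of order $h^2$ therefore decide where the eigenvalues lie. We begin by excluding large ones.

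\begin{lemma}\label{high}
Fix $b_0>0$. There are $h_0,\Lambda>0$ such that $P(h\lambda;a)$ is injective on even functions whenever
\[
0<h<h_0,\qquad0\le\beta\le\beta_*+b_0h^2,\qquad0\le\Re\lambda\le2\beta_*,\qquad|\Im\lambda|\ge\Lambda .
\]
\end{lemma}
\begin{proof}
Otherwise, after conjugation if necessary, there is a sequence of even solutions of $Pg=0$ with $h\to0$ and $\tau=\Im\lambda\to+\infty$. We omit the index and pass to subsequences freely. Normalize $\|g\|=1$ and $g(0)\ge0$, where $\|\cdot\|$ is the norm of $L^2(0,1)$. Put $\xi=h\tau$ and $V=V_{\min(\beta,\beta_*)}$. Then $k=i\xi+O(h)$ and $U-V=O(h^2)$ in $C^2$. Let $\beta\to\beta_\infty$ and $V\to V_\infty$.

\emph{Step 1. Energy estimates.} Testing with $\bar g$ gives
\begin{multline*}
\|g''\|^2-\big(k^2+(k-2a)^2\big)\|g'\|^2+k^2(k-2a)^2\\
+(\lambda-2\beta)\int_0^1U(|g'|^2-k^2|g|^2)+\lambda\int_0^1\big(U'g'\bar g+U''|g|^2\big)=0 .
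\end{multline*}
Let $N^2=\|g'\|^2+\xi^2\ge1$. Since $\|g'\|^2\le\|g''\|$, the real part yields
\[
N^4\le\|g''\|^2+2\xi^2\|g'\|^2+\xi^4\le C(N^2+\tau N).
\]
Hence $N\le C\tau^{1/3}$, $\|g''\|\le C\tau^{2/3}$, and $\|g\|_{C^1}\le C\tau^{1/2}$. As $h\tau\le N$, also $hN\to0$. The imaginary part, divided by $\tau$, now gives
\begin{equation}\label{imag}
\int_0^1V(|g'|^2+\xi^2|g|^2)+\tfrac12V''|g|^2=O(h^2N^2+N/\tau)\to0 .
\end{equation}
So $\int V|g'|^2\le C$, and $g\to g_\infty$ weakly in $L^2$ and locally uniformly on $[0,1)$.

We claim $g_\infty\ne0$. If $\beta_\infty<\beta_*$, then $V\ge c(1-y)$, so $|g|^2\le C(1+|\log(1-y)|)$ and the convergence is strong in $L^2$. If $\beta_\infty=\beta_*$ and $g_\infty=0$, then $\int V''|g|^2\to V_\infty''(1)>0$, contradicting \eqref{imag}. The claim and \eqref{imag} show that $\xi$ is bounded, say $\xi\to\xi_\infty\ge0$.

\emph{Step 2. The core.} Integrate $Pg=0$ over $(0,y)$ and replace $U$ by $V$. Since $|k-2a|/|k|\to1$, we get
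\begin{equation}\label{core}
T_\lambda g=\lambda k^2R_0,\qquad R_0(y)=\int_0^yVg+O\big(\|g\|_{C^1}/\tau\big)\to\int_0^yV_\infty g_\infty\quad\text{uniformly on }[0,1].
\end{equation}
Divide by $\lambda$ and pass to the limit in distributions. Then $\sigma=g_\infty/V_\infty$ satisfies
\[
V_\infty^2\sigma'=\xi_\infty^2\int_0^yV_\infty^2\sigma .
\]
As $\sigma\not\equiv0$ and $\sigma(0)\ge0$, it follows that $\sigma>0$. Thus $p_0:=\int_0^1V_\infty g_\infty>0$.

\emph{Step 3. The wall layer.} Uniformly in $\beta$, the quantity $V(1-d)$ is comparable to $|V'(1)|d+d^2$ for $0\le d\le1$. Define $\ell\to0$ by $\tau\ell^2V(1-\ell)=1$. For $0\le t\le1/\ell$ set
\[
W(t)=\frac{V(1-\ell t)}{V(1-\ell)},\qquad G(t)=\frac1{\ell^3\tau\xi^2}\Big(g-\frac{g(0)}{V(0)}V\Big)(1-\ell t),\qquad H=WG'-W'G .
\]
Then $|W''|\le C$, $W(1)=1$, and $W(r)/r\ge cW(t)/t$ for $r\ge t$. Moreover $W$ converges locally smoothly to a nonzero polynomial $W_\infty=\gamma_0t+\frac12\gamma t^2$ with $\gamma_0,\gamma\ge0$. We have
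\[
G(0)=0,\qquad G'(0)\in(-\infty,0],\qquad G(1/\ell)=H(1/\ell)=0 .
\]
By \eqref{T} and \eqref{core},
\begin{equation}\label{layer}
G'''-\frac{\lambda-2\beta}\tau WG'+\frac\lambda\tau W'G=\Big(\frac{H'}W\Big)'+\frac{W''}{W^2}H-\frac{\lambda-2\beta}\tau H=R,
\end{equation}
where $R$ is uniformly bounded and $R\to ip_0$ locally uniformly.

Let $t_0$ be large and fixed, and let $\zeta$ be a real Lipschitz function vanishing for $t\le t_0$. Test \eqref{layer} with $\zeta^2\bar H$ and add the real and imaginary parts. Since $(\lambda-2\beta)/\tau\to i$ and $W\ge ct$ for $t\ge1$, Young's inequality gives
\[
\int\zeta^2|H|^2\le C\int\zeta^2|R|^2+\frac C{t_0}\int\zeta'^2|H|^2 .
\]
Choosing $\zeta=\min\{(t-t_0)_+,1\}e^{-|t-r|}$ yields, for $r\ge t_0+1$,
\begin{equation}\label{local}
\|H\|_{L^2(r,r+1)}^2\le C\int_{t\ge t_0}e^{-2|t-r|}|R|^2\,dt+Ce^{-2(r-t_0)}\|H\|^2_{L^2(t_0,t_0+1)},
\end{equation}
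where $H$ and $R$ are extended by zero beyond $1/\ell$.

Let $n=1+|G'(0)|+|G''(0)|$. By the third order equation in \eqref{layer}, $G/n$ converges in $C^2_{loc}[0,\infty)$. By \eqref{local}, $H/n$ is bounded in $L^2(r,r+1)$ uniformly in $r$. Therefore
\[
|G(t)|=W(t)\Big|\int_t^{1/\ell}\frac H{W^2}\Big|\le\frac{Cnt}{W(t)}\qquad\text{for }t\ge1 .
\]

\emph{Step 4. The limit problem.} From now on $G,H,W$ denote the limits of $G/n$, $H/n$, $W$, and $p_1=\lim p_0/n\ge0$. Then
\begin{equation}\label{limit}
G'''=i(H+p_1),\qquad G(0)=0,\qquad G'(0)\le0,\qquad G'''(0)=ip_1 .
\end{equation}
The function $G$ is bounded and $\gamma G=O(1/t)$. It is not zero, since either $p_1>0$ or $|G'(0)|+|G''(0)|=1$.

The function $H_1=H+p_1$ is uniformly locally square integrable and solves
\[
(H_1'/W)'+\gamma H_1/W^2-iH_1=\gamma p_1/W^2=O(t^{-4}).
\]
The proof of \eqref{local}, with an additional cutoff at infinity, gives $\|G'''\|_{L^2(r,r+1)}=O(r^{-4})$. As $G$ is bounded, $G''=O(t^{-3})$ and $G'=O(t^{-2})$. These bounds justify the integrations by parts below.

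Differentiating \eqref{limit} gives $G''''=i(WG''-\gamma G)$. Testing with $\bar G''$ and taking real parts, we get
\[
\int_0^\infty|G'''|^2=-p_1\Im G''(0).
\]
The left side is positive, because a bounded polynomial vanishing at $0$ is zero. So $\Im G''(0)<0$. Testing with $\bar G$ and taking imaginary parts, we get
\[
G'(0)\Im G''(0)=-\int_0^\infty\Big(W|G'|^2+\frac\gamma2|G|^2\Big)-\frac12\lim_{t\to\infty}W'|G|^2<0 .
\]
This contradicts $G'(0)\le0$.
\end{proof}

For bounded $\lambda$ we use a determinant. Let $g_1,g_2$ be the even solutions of the differential equation $Pg=0$ with
\[
(g_1,g_1'')(0)=(U,U'')(0),\qquad(g_2,g_2'')(0)=(0,1).
\]
Then $P$ has a nontrivial even kernel exactly at the zeros of
\[
\cD=\big[g_1(g_2'+\Gamma^{-1}g_2'')-g_2(g_1'+\Gamma^{-1}g_1'')\big]_{y=1}.
\]
This function is analytic in $(\lambda,\beta,h^2,\Gamma^{-1})$ and is real for real arguments.

\begin{lemma}\label{g2}
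If $h=0$, $0\le\beta\le\beta_*$, and $\Re\lambda\ge0$, then $g_2(1)\ne0$.
\end{lemma}
\begin{proof}
By parity $T_\lambda g_2=0$. So $K=Vg_2'-V'g_2\not\equiv0$ satisfies $\cA K=\lambda K$ and $K(0)=0$. Suppose $g_2(1)=0$. Then $K/V$ is bounded and $K'(1)=0$. Testing with $\bar K$ produces no boundary terms and shows that $\lambda$ is real, so $\lambda\ge0$. With $w=g_2'$ and $z=-V'$, the equation becomes
\[
(w'z-wz')'=\lambda z(Vw+zg_2).
\]
Hence $w/z$, which is positive near $0$, is nondecreasing as long as $w>0$. So $w>0$ on $(0,1)$ and $g_2(1)>0$, a contradiction.
\end{proof}

A direct computation from \eqref{JH} and \eqref{P} gives
\[
PU=h^2\lambda(\lambda-2\beta)\big[2U''-\lambda U^2+h^2\lambda(\lambda-2\beta)U\big].
\]
Hence $g_1=U+h^2\lambda(\lambda-2\beta)q_0$, where $q_0$ is even and analytic in the parameters. Put $q=q_0-q_0(1)g_2/g_2(1)$. By Lemma \ref{g2}, this is defined for small $h$ and bounded $\lambda$ with $\Re\lambda\ge0$. For $\Gamma=\infty$ we obtain
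\begin{equation}\label{disp}
\cD/g_2(1)=-U'(1)-h^2\lambda(\lambda-2\beta)\,q'(1).
\end{equation}
Let $m(\lambda)$ be the value of $q'(1)$ at $h=0$, $\beta=\beta_*$. At these parameter values,
\begin{equation}\label{q}
T_\lambda q=\lambda\int_0^yV^2-2V',\qquad q(1)=0 .
\end{equation}

\begin{lemma}\label{m}
For $\Re\lambda\ge0$ one has $\Re m(\lambda)\ge m(\Re\lambda)>0$.
\end{lemma}
\begin{proof}
Write $\beta=\beta_*$, and define on $[0,1]$
\[
Q=\int_0^yV^2-\frac13yV^2,\qquad K_0=-\sqrt V\,V',\qquad r=Q/K_0 .
\]

\emph{Step 1. A formula for $m$.} Since $V''+\beta V^2$ is constant,
\[
T_\lambda(y^2V)=12V'+6\beta\int_0^yV^2-2(\lambda+\beta)yV^2 .
\]
By \eqref{q}, the function $\tilde q=q+y^2V/6$ satisfies $T_\lambda\tilde q=(\lambda+\beta)Q$, $\tilde q(1)=0$, and $\tilde q'(1)=m$. So $K=V\tilde q'-V'\tilde q$ satisfies
\[
(\cA-\lambda)K=(\lambda+\beta)Q,\qquad K(0)=0,\qquad(K/V)(1)=-m .
\]
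By \eqref{marginal}, $(\sqrt V)''=-\frac\beta3V^{3/2}$, whence $T_{-\beta}\sqrt V=0$. This means $\cA K_0=-\beta K_0$. Also $K_0(0)=0$ and $c_0:=(K_0/V)(1)>0$.

Let $\chi=Vg_2'-V'g_2$. Then $\cA\chi=\lambda\chi$ and $\chi(0)=\chi(1)=0$, and $\chi'(1)=-V''(1)g_2(1)\ne0$. Since $V$ has a double zero at $1$, every $\tilde K$ with $\tilde K/V$ smooth satisfies
\[
\lim_{y\to1}(\chi'\tilde K-\chi\tilde K')/V=-\chi'(1)\,(\tilde K/V)(1).
\]
Define $j=j_\lambda=-(\chi'K_0-\chi K_0')/(c_0\chi'(1)V)$. Then $j'=-(\lambda+\beta)K_0\chi/(c_0\chi'(1))$ and
\begin{equation}\label{j}
(j'/K_0^2)'=(\lambda+\beta)Vj/K_0^2,\qquad j(0)=0,\qquad j(1)=1 .
\end{equation}
Green's formula for $\chi$ and $K$ gives $(\lambda+\beta)\int_0^1\chi Q=-m\chi'(1)$. Since $1-j=O((1-y)^4)$ and $r=O((1-y)^{-2})$, it follows that
\begin{equation}\label{mformula}
m(\lambda)=c_0\int_0^1j_\lambda'\,r=c_0\Big(r(0)+\int_0^1(1-j_\lambda)\,r'\Big).
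\end{equation}

\emph{Step 2. Signs.} We have $Q'=\frac23V^2(1-yV'/V)>0$ and $K_0'=\frac23\beta\sqrt V(2V^2-V(0)^2)$. On the initial interval where $K_0'>0$,
\[
\frac{Q'}{K_0'}=\frac1\beta\Big(1-\frac{yV'}V\Big)\frac1{2V^{1/2}-V(0)^2V^{-3/2}} .
\]
Both factors are positive and increasing in $y$, the first one by \eqref{marginal}. As $Q(0)=K_0(0)=0$, the quotient $r$ is increasing there, and $r(0)>0$. Where $K_0'\le0$, clearly $r'>0$.

The maximum principle for \eqref{j} gives $0\le j_{\Re\lambda}\le1$. Where $j_\lambda\ne0$, the function $|j_\lambda|$ is a subsolution of \eqref{j} with $\lambda$ replaced by $\Re\lambda$. Hence $|j_\lambda|\le j_{\Re\lambda}$, and \eqref{mformula} proves the lemma.
\end{proof}

We can now describe the collision. In the next statement $\cD$ is viewed as a function of $(k,a)$.

\begin{pro}\label{wedge}
Let $h>0$ be sufficiently small, and let $\Gamma\le\infty$ be sufficiently large depending on $h$. There are $k_c>0$ and $0<a_0<a_c<4.8h$ such that $U$ is defined for $-a_0\le a\le a_c+a_0$ and the following hold.
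\begin{enumerate}
\item[(i)] On odd functions, $P(i\xi;a)$ is invertible for $\xi\in\R$ and $-a_0\le a\le a_c$.
\item[(ii)] On even functions, $P(k;0)$ is invertible for $0\le\Re k\le k_c$, and $P(k_c+i\xi;a)$ is invertible for $\xi\in\R$ and $-a_0\le a\le a_c$, unless $(\xi,a)=(0,a_c)$.
\item[(iii)] At $(k_c,a_c)$ the even kernel is one-dimensional, $\cD=\cD_k=0$, and $\cD_a\cD_{kk}>0$.
\end{enumerate}
\end{pro}
\begin{proof}
The function $M(\lambda)=\lambda(\lambda-2\beta_*)m(\lambda)$ is negative on $(0,2\beta_*)$ and vanishes at the endpoints. Let $\lambda_*$ be a point where it attains its minimum on this interval. For $\lambda=\lambda_*+i\tau$,
\[
\Re\big(\lambda(2\beta_*-\lambda)\big)=\lambda_*(2\beta_*-\lambda_*)+\tau^2 .
\]
By Lemma \ref{m}, $-M(\lambda)$ is a product of two numbers with positive real part, so $M(\lambda)\notin[0,\infty)$. Moreover $|M(\lambda)|\ge|M(\lambda_*)|+m(\lambda_*)\tau^2$. Since $M'(\lambda_*)=0$, we conclude that
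\begin{equation}\label{M}
M''(\lambda_*)>0,\qquad M(\lambda_*+i\tau)\notin[M(\lambda_*),\infty)\quad\text{for }\tau\ne0 .
\end{equation}

Let first $\Gamma=\infty$, and write $\beta=\beta_*+h^2b$. By \eqref{disp} and \eqref{marginal}, $E=\cD/(h^2g_2(1))$ is analytic in $(\lambda,b,h^2)$, and
\[
E|_{h=0}=e_0-e_1b-M(\lambda),\qquad e_0\in\R,\quad e_1=\partial_\beta V'(1)>0 .
\]
Define $b_*$ by $e_0-e_1b_*=M(\lambda_*)$. By the implicit function theorem, the system $E=E_\lambda=0$ has a real solution $(\lambda_c,b_c)$ which tends to $(\lambda_*,b_*)$ as $h\to0$. There $E_b<0$ and $E_{\lambda\lambda}<0$. Put $k_c=h\lambda_c$ and $a_c=h(\beta_*+h^2b_c)$. As $g_2(1)\ne0$, (iii) holds. Since $\Re E(\lambda_c+i\tau,b)$ is even in $\tau$,
\begin{equation}\label{near}
\Re E(\lambda_c+i\tau,b)\ge c(\tau^2+b_c-b)
\end{equation}
for $b\le b_c$ and $(\tau,b)$ in a neighborhood of $(0,b_*)$ independent of $h$.

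Apply Lemmas \ref{odd} and \ref{high} with $b_0=|b_*|+1$. The first gives (i) for $a\ge0$. Suppose that, along a sequence $h\to0$, $\cD$ vanishes at $\lambda=\lambda_c+i\tau$ and $a\in[0,a_c]$, with $(\tau,a)\ne(0,a_c)$. By Lemma \ref{high}, $\tau$ is bounded. Then \eqref{disp} gives $U'(1)=O(h^2)$, so $b$ is bounded by Lemma \ref{profile}. Every limit point $(\tau,b)$ satisfies
\[
M(\lambda_*+i\tau)=e_0-e_1b\ge M(\lambda_*).
\]
By \eqref{M} it equals $(0,b_*)$, which contradicts \eqref{near}. For $a=0$ one has $U'(1)=-3$, so Lemma \ref{high} and \eqref{disp} exclude all zeros with $0\le\Re\lambda\le\lambda_c$. This proves (ii) for $a\ge0$.

Now fix $h$. By \eqref{coercive}, only a compact set of $\xi$ matters. The function $\cD$ and the analogous determinant for odd solutions are analytic in $(k,a,\Gamma^{-1})$. For small $\Gamma^{-1}$, the solution of $\cD=\cD_k=0$ persists by the implicit function theorem, and so does \eqref{near} in a fixed neighborhood of it. Elsewhere, including small negative $a$, the determinants remain nonzero by compactness.
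\end{proof}

\section{Symmetric flows in slowly varying channels}
From now on $h=2/\Phi$ is fixed, and so small that Proposition \ref{wedge} applies and $\tan(4.9h)<5h$. This defines $\Phi_0$.

\begin{definition}\label{cross}
Let $J$ be a compact interval. A $C^1$ family of bounded operators $L_\mu$, $\mu\in J$, has a \emph{simple crossing} if there is a rank one operator $z\otimes e:\varphi\mapsto\langle e,\varphi\rangle z$ such that $L_\mu+z\otimes e$ is invertible for all $\mu\in J$, and
\[
d(\mu)=1-\langle e,(L_\mu+z\otimes e)^{-1}z\rangle
\]
has a simple zero $\mu_0$ in the interior of $J$.
\end{definition}

This property is stable under perturbations which are small in $C^1(J)$, and under composition with fixed isomorphisms. It implies that $L_{\mu_0}$ is Fredholm of index zero. Its kernel and that of its adjoint are spanned by $\varphi_0=(L_{\mu_0}+z\otimes e)^{-1}z$ and $\varphi_0^*=((L_{\mu_0}+z\otimes e)^{-1})^*e$, and
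\begin{equation}\label{trans}
\langle\partial_\mu L_{\mu_0}\varphi_0,\varphi_0^*\rangle=d'(\mu_0)\ne0 .
\end{equation}

\begin{pro}\label{sym}
There are a compact interval $J$ and functions $a,B\in C_c^\infty(\R)$, depending smoothly on $\mu\in J$ and supported in a fixed interval, with $\int a=0$ and $|a|<4.9h$, such that the following holds. The equation $\cF(\psi)=0$ with
\[
\Gamma=2\alpha e^\rho+B^2
\]
has a smooth family of odd solutions $\psi_\mu\in\Psi_\infty+X$. The linearization $L_\mu=D\cF(\psi_\mu)$ is invertible on odd functions and has a simple crossing on even functions.
\end{pro}
\begin{proof}
\emph{Step 1. The channel.} If $\alpha<\infty$, fix a finite $\Gamma_0>4\alpha$ to which Proposition \ref{wedge} applies. If $\alpha=\infty$, take $B=0$ and let all friction coefficients below be $\infty$. Choose $A,\kappa,\zeta,v\in C_c^\infty(\R)$ such that
\begin{itemize}
\item $-a_0/a_c\le A\le1$, $A=1$ on $[-1,1]$, $\int_\R A=0$, and $\int_{-\infty}^tA\le0$ for all $t$;
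\item $0\le\kappa\le k_c$, and $\kappa=k_c$ on an interval containing $\operatorname{supp}A$;
\item $0\le\zeta\le1$, and $\zeta=1$ on $\operatorname{supp}\kappa$;
\item $v\not\equiv0$, $\int v=0$, and $\operatorname{supp}v\subset(-1,1)$.
\end{itemize}
For small $\varepsilon>0$ put $\delta=\varepsilon^5$ and
\[
a(s)=(a_c-\varepsilon^2)A(\delta s)+\varepsilon^2\mu\,v(\varepsilon s),\qquad B(s)=\zeta(\delta s)\big(\Gamma_0-2\alpha e^{\rho(s,1)}\big)^{1/2}.
\]
So the channel first narrows slowly, and then opens at almost the critical angle. The interval $J$ is chosen in Step 5, independently of $\varepsilon$. All error estimates below hold in $C^1(J)$.

We have $\|a'\|_{H^m}=O(\varepsilon^{5/2})$ for every $m$, and $\bar\rho\le C\varepsilon$. By \eqref{rhoest}, $\rho\le C\varepsilon$, so $B$ is smooth. Let $\tilde\Gamma(s)=2\alpha+\zeta(\delta s)^2(\Gamma_0-2\alpha)$. Since $\bar\rho=0$ where $\zeta(\delta s)\ne1$, \eqref{rhoest} also gives
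\begin{equation}\label{coef}
\nabla\rho-(a,0),\quad\partial_\nu\rho,\quad\Gamma-\tilde\Gamma\ =\ O(\varepsilon^{5/2})\qquad\text{in }L^2\cap L^\infty .
\end{equation}

\emph{Step 2. The symmetric solution.} Let $\tilde\psi(s,y)=\int_0^yU$, where $U$ solves \eqref{JH} with parameters $a(s),\tilde\Gamma(s)$. This is well defined, because $a=0$ where $\tilde\Gamma\ne\Gamma_0$, and $\tilde\psi-\Psi_\infty\in X$. The function $\partial_s\tilde\psi$ is $O(\varepsilon^{5/2})$ in every $H^m(S)$. In \eqref{F}, use \eqref{coef} and integrate by parts the $s$-derivatives falling on $\eta$. The leading terms vanish for each $s$ by \eqref{JH}, so
\[
\|\cF(\tilde\psi)\|_{X'}=O(\varepsilon^{5/2}).
\]
Likewise $D\cF(\tilde\psi)=\tilde L_\mu+O(\varepsilon^{5/2})$. Here $\tilde L_\mu$ is the local operator obtained by inserting $a(s),\tilde\Gamma(s)$ into the coefficients of the linearized form for a wedge.

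By Lemma \ref{pois}, Proposition \ref{wedge}(i), and Lemma \ref{glue}, $\tilde L_\mu$ has a uniformly bounded inverse on odd functions. The contraction principle gives odd solutions $\psi_\mu$, smooth in $\mu$, with $\|\psi_\mu-\tilde\psi\|_X=O(\varepsilon^{5/2})$. Hence $L_\mu=\tilde L_\mu+O(\varepsilon^{5/2})$, and $L_\mu$ is invertible on odd functions.

\emph{Step 3. Reduction to the wedge.} From here on all operators act on even functions. Let $\Theta'(s)=\kappa(\delta s)$. For fixed $\varepsilon$, $\Theta$ is bounded, so multiplication by $e^\Theta$ is an isomorphism independent of $\mu$. In a bilinear form, conjugation by $e^\Theta$ only replaces $\partial_s$ by $\partial_s\pm\kappa(\delta s)$. It therefore preserves the error estimates of Step 2. Taylor expansion in $a$ gives
\[
e^{-\Theta}L_\mu e^\Theta=L+\varepsilon^2\mu\,v(\varepsilon s)P_a(k_c+\partial_s)+O(\varepsilon^{5/2}),
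\]
where $L=e^{-\Theta}\tilde L_0e^\Theta$ and $P_a(k)=\partial_aP(k;a_c)$. The derivative $\partial_a$ includes the dependence of $U$ on $a$.

The coefficients of $L$ have $s$-derivatives of size $O(\delta)$. Up to $O(\delta)$, its frozen operators are $P(\kappa+\partial_s;a)$, with parameters $(a,\Gamma,\kappa)$ in
\[
\{0\}\times[2\alpha,\Gamma_0]\times\{0\}\ \cup\ \{0\}\times\{\Gamma_0\}\times[0,k_c]\ \cup\ [-a_0,a_c-\varepsilon^2]\times\{\Gamma_0\}\times\{k_c\}.
\]
They are invertible by Lemma \ref{pois} and Proposition \ref{wedge}(ii). By \eqref{resolvent} below, their inverses are $O(\varepsilon^{-2})$. Lemma \ref{glue} with $T=\delta^{-1/2}$ and $\vartheta=C\delta^{1/2}$ yields $\|L^{-1}\|\le C\varepsilon^{-2}$.

For $|s|\le1/\delta$, $L$ coincides with $L_c=P(k_c+\partial_s;a_c-\varepsilon^2)$. Let $\chi(\delta s)$ be a cutoff supported there and equal to $1$ on the support of $v(\varepsilon s)$. Its commutator with $L_c$ is $O(\delta)$. So $L^{-1}\chi$ and $L_c^{-1}\chi$ both equal $\chi L_c^{-1}+O(\delta\varepsilon^{-4})$. Therefore
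\begin{equation}\label{BS}
L^{-1}e^{-\Theta}L_\mu e^\Theta=I+\varepsilon^2\mu\,L_c^{-1}v(\varepsilon s)P_a(k_c+\partial_s)+O(\varepsilon^{1/2}).
\end{equation}

\emph{Step 4. The singular part of the inverse.} The operator $\mathcal N=\cD P^{-1}:Y'\to Y$ is analytic near $(k_c,a_c)$. For right sides in $L^2$ this follows from variation of constants and Cramer's rule. The general case follows from $P^{-1}=P_0^{-1}-P^{-1}(P-P_0)P_0^{-1}$, where $P_0=\partial_y^4$ with the same boundary conditions, since $P-P_0$ maps $Y$ into $L^2$.

Let the real function $g_c$ span the kernel of $P(k_c;a_c)$. At this point $P\mathcal N=0$, so $\mathcal N=\cD_a\,g_c\otimes g_c^*$ for some $g_c^*\in Y$. Differentiating $\mathcal NP=\cD I$ in $a$ and applying the result to $g_c$ gives $\langle P_a(k_c)g_c,g_c^*\rangle=1$. Put $c_1=\cD_{kk}/(2\cD_a)>0$. By Proposition \ref{wedge}(iii), for small $|\xi|$ and small $a_c-a>0$,
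\begin{equation}\label{resolvent}
P(k_c+i\xi;a)^{-1}=-\frac{g_c\otimes g_c^*+O(|\xi|+a_c-a)}{a_c-a+c_1\xi^2}.
\end{equation}
Let $\Pi_0$ be the Fourier projection onto $|\xi|\le1$. Using \eqref{coercive} and Proposition \ref{wedge}(ii) for the remaining $\xi$, we obtain, as operators $X'\to X$,
\begin{equation}\label{Lc}
\varepsilon^2L_c^{-1}=-\Pi_0(1-c_1\varepsilon^{-2}\partial_s^2)^{-1}g_c\otimes g_c^*+O(\varepsilon).
\end{equation}

\emph{Step 5. The crossing.} The operator $(1-c_1\varepsilon^{-2}\partial_s^2)^{-1}\partial_s$ and the commutator $[\partial_s,v(\varepsilon s)]$ are $O(\varepsilon)$. So after inserting \eqref{Lc} in \eqref{BS}, we may replace $P_a(k_c+\partial_s)$ by $P_a(k_c)$. On $L^2(\R)$ let $\cG=(1-c_1\partial^2)^{-1/2}$ and $(S_\varepsilon w)(s)=\varepsilon^{1/2}w(\varepsilon s)$. Define uniformly bounded operators $E_1:L^2(\R)\to X$ and $E_2:X\to L^2(\R)$ by
\[
E_1w=(\Pi_0S_\varepsilon\cG w)\,g_c,\qquad E_2\varphi=\cG\,v\,S_\varepsilon^{-1}\langle P_a(k_c)\varphi,g_c^*\rangle,
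\]
where the pairing is in $y$. Then
\[
L^{-1}e^{-\Theta}L_\mu e^\Theta=I-\mu E_1E_2+O(\varepsilon^{1/2}),\qquad E_2E_1=\cK+O(\varepsilon),\qquad\cK=\cG v\cG .
\]
The operator $\cK$ is compact and self-adjoint. It has a positive eigenvalue $1/\mu_*$, because $v$ is positive somewhere. If $w_*$ is a normalized eigenfunction, then $\cG w_*$ is a decaying solution of $w-c_1w''=\mu_*vw$. So the eigenvalue is simple. Hence $I-\cK(\mu-w_*\otimes w_*)$ is invertible for $\mu$ in a small interval $J$ centered at $\mu_*$.

In Definition \ref{cross} take $z=E_1w_*$ and $\langle e,\varphi\rangle=(E_2\varphi,w_*)_{L^2}$. With $Q=\mu-w_*\otimes w_*$, we have $I-\mu E_1E_2+z\otimes e=I-E_1QE_2$. Its inverse
\[
I+E_1Q(I-E_2E_1Q)^{-1}E_2
\]
is uniformly bounded. So the error $O(\varepsilon^{1/2})$ does not affect invertibility, and as $\varepsilon\to0$,
\[
d(\mu)\to1-\big((I-\cK Q)^{-1}\cK w_*,w_*\big)=\frac{\mu_*-\mu}{\mu_*-\mu+1}\qquad\text{in }C^1(J).
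\]
Fixing a small $\varepsilon$ completes the proof.
\end{proof}

\section{Slip boundary conditions}
If $\alpha=\infty$, Proposition \ref{sym} already concerns the original problem. Let now $\alpha<\infty$, and keep $a,B,\rho,\cF$ as in that proposition. We reproduce the additional friction $B^2$ by the wall angle
\[
a_n=a+(n^{-3/2}B\cos ns)' .
\]
For large $n$ one has $|a_n|<4.9h$. By \eqref{rho}, the function $\rho$ is replaced by $\rho+\varrho$, where $\varrho=O(n^{-1/2})$ in $L^2\cap L^\infty(S)$. On $\partial S$,
\begin{equation}\label{varrho}
\varrho=n^{-1/2}B\cos ns+O(n^{-3/2}),\qquad\partial_\nu\varrho=n^{1/2}B\cos ns+O(n^{-1/2})\qquad\text{in }L^2\cap L^\infty .
\end{equation}
Consider \eqref{NS}--\eqref{BC} in the new channel, with the given constant $\alpha$, and still test with $e^{2\rho}\eta$. The resulting equation is $\cF_n(\psi)=0$, where
\[
\langle\cF_n(\psi),\eta\rangle=\int_Se^{-2\varrho}\Delta\psi\,\{\cdots\}+\int_{\partial S}e^{-2\varrho}\big(2\alpha e^{\rho+\varrho}-2\partial_\nu\rho-2\partial_\nu\varrho\big)\psi_\nu\eta_\nu,
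\]
and the braces are those of \eqref{F}.

\begin{lemma}\label{rough}
There are linear operators $C_n$, defined on $\R\Psi_\infty+X$ with values in $X$, smooth in $\mu$ and commuting with the reflection, such that $I+C_n$ is invertible on $X$ for large $n$ and
\[
(I+C_n)^*\cF_n\big((I+C_n)\psi\big)=\cF(\psi)+o(1).
\]
Here $o(1)$ denotes a quadratic polynomial in $\psi-\Psi_\infty\in X$, with values in $X'$, whose coefficients tend to zero in norm together with their $\mu$-derivatives.
\end{lemma}
\begin{proof}
\emph{Step 1. The oscillating term.} For functions on $\partial S$ put
\[
q(w_1,w_2)=-2n^{1/2}\int_{\partial S}B\cos(ns)\,w_1w_2,\qquad b(w_1,w_2)=\int_{\partial S}B^2w_1w_2 .
\]
If two frequencies add up to $n$, one of them is at least $n/2$. Hence
\begin{equation}\label{osc}
\Big|\int_\R e^{ins}w_1w_2\Big|\le Cn^{-1/2}\big(\|w_1\|_{L^2}\|w_2\|_{H^{1/2}}+\|w_1\|_{H^{1/2}}\|w_2\|_{L^2}\big).
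\end{equation}
By \eqref{varrho}, $-2e^{-2\varrho}\partial_\nu\varrho=-2n^{1/2}B\cos ns+2B^2(1+\cos2ns)+O(n^{-1/2})$. The traces $\psi_\nu,\eta_\nu$ are locally in $H^{1/2}$, so the term with $\cos2ns$ is negligible by \eqref{osc}. As $\cF$ already contains one copy of $b$,
\begin{equation}\label{Fn}
\langle\cF_n(\psi),\eta\rangle=\langle\cF(\psi),\eta\rangle+b(\psi_\nu,\eta_\nu)+q(\psi_\nu,\eta_\nu)+o(1).
\end{equation}
Let $\Pi$ be mollification in $s$ at scale $n^{-1/4}$, with a compactly supported kernel. Then $\|(1-\Pi)w\|_{L^2}\le Cn^{-1/8}\|w\|_{H^{1/2}}$, so $q((1-\Pi)\psi_\nu,(1-\Pi)\eta_\nu)=o(1)$ by \eqref{osc}. One integration by parts gives $q(\Pi\psi_\nu,\Pi\eta_\nu)=O(n^{-1/4})$. Therefore
\begin{equation}\label{split}
q(\psi_\nu,\eta_\nu)=q(\Pi\psi_\nu,\eta_\nu)+q(\psi_\nu,\Pi\eta_\nu)+o(1).
\end{equation}

\emph{Step 2. The corrector.} Let $d$ be the distance to $\partial S$, and let $\chi(d)$ be a cutoff equal to $1$ near $0$ and supported in $d<1/2$. Near each wall define
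\[
C_n\psi=-t_\psi(s)\,d\,e^{-nd}\chi(d),\qquad t_\psi=n^{-1/2}B\cos(ns)\,\Pi\psi_\nu,
\]
so that $\partial_\nu C_n\psi=t_\psi$. These functions are supported in a fixed compact set. Relative to the $L^2$ norm of $\psi_\nu$ near $\operatorname{supp}B$, we have
\[
\|t_\psi\|_{L^2}=O(n^{-1/2}),\qquad\|t_\psi''+n^2t_\psi\|_{L^2}=O(n^{3/4}),\qquad\|C_n\psi\|_{H^2}=O(1),
\]
and $\|C_n\psi\|_{W^{1,4}}+\|\Delta C_n\psi\|_{L^{3/2}}=o(1)$. In particular $\|C_n^2\|\to0$, so $I+C_n$ is invertible. These bounds also show that the substitution $\psi\to\psi+C_n\psi$, $\eta\to\eta+C_n\eta$ changes every term of \eqref{Fn} by $o(1)$, except $\int\Delta\psi\Delta\eta$ and $q$.

Put $H=2nt_\psi e^{-nd}\chi$. Then $\Delta C_n\psi=H+o(1)$ in $L^2(S)$, and $\Delta H=2n(t_\psi''+n^2t_\psi)e^{-nd}\chi$ up to exponentially small terms. Since $\|\eta(\cdot,d)\|_{L^2}\le Cd\|\eta\|_X$, we get $\int\eta\Delta H=O(n^{-1/4})$. Green's formula yields
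\begin{equation}\label{green}
\int_S\Delta C_n\psi\,\Delta\eta=2n\int_{\partial S}t_\psi\eta_\nu+o(1)=-q(\Pi\psi_\nu,\eta_\nu)+o(1).
\end{equation}
The same holds with $\psi$ and $\eta$ exchanged, because $\psi$ is constant on each wall. By \eqref{split} and \eqref{green},
\begin{multline*}
\int_S\Delta(\psi+C_n\psi)\,\Delta(\eta+C_n\eta)+q(\psi_\nu+t_\psi,\eta_\nu+t_\eta)\\
=\int_S\Delta\psi\,\Delta\eta-q(\Pi\psi_\nu,t_\eta)+q(\psi_\nu,t_\eta)+q(t_\psi,\eta_\nu)+o(1).
\end{multline*}
Each of the three values of $q$ on the right equals $-b(\psi_\nu,\eta_\nu)+o(1)$, by $2\cos^2ns=1+\cos2ns$ and \eqref{osc}. Their signed sum cancels the term $b$ in \eqref{Fn}.

Finally, $\mu$ enters only through $B$ and $\rho$. Their $\mu$-derivatives are functions of the same type, so all the estimates survive differentiation in $\mu$.
\end{proof}

\section{Non-uniqueness of solutions}

\begin{proof}[Proof of Theorem \ref{coanda}]
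If $\alpha=\infty$, let $\mathcal R(\psi,\mu)=\cF(\psi)$ be the map of Proposition \ref{sym}. If $\alpha<\infty$, let $\mathcal R(\psi,\mu)=(I+C_n)^*\cF_n((I+C_n)\psi)$ with $n$ large. In both cases $\mathcal R$ is smooth and commutes with the reflection. By Lemma \ref{reg}, distinct zeros of $\mathcal R(\cdot,\mu)$ give distinct solutions of \eqref{NS}, \eqref{BC}, \eqref{decay} in a channel $\Omega_\mu$ with slope less than $5h=10/\Phi$.

The map $\mathcal R$ has a smooth family of odd zeros $\psi_\mu$, at which the linearization is invertible on odd functions and has a simple crossing, at some $\mu_0$, on even functions. For $\alpha=\infty$ this is Proposition \ref{sym}. For $\alpha<\infty$ it follows from Lemma \ref{rough}, the implicit function theorem in the odd subspace, and the stability of simple crossings.

We now argue as in Crandall and Rabinowitz \cite{CR}. The kernel and cokernel at $\mu_0$ are spanned by even functions $\varphi_0$ and $\varphi_0^*$, on which the reflection acts as $-1$. We perform the Lyapunov-Schmidt reduction with reflection-invariant complements, and let $t$ be the $\varphi_0$-component of $\psi-\psi_\mu$. This gives a smooth scalar equation which is odd in $t$. So it has the form $t\,r(t,\mu)=0$ with $r$ even in $t$. Here $r(0,\mu_0)=0$, and $r_\mu(0,\mu_0)\ne0$ by \eqref{trans}.

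Thus $r=0$ defines a smooth even function $\mu(t)$. The solutions with parameters $t$ and $-t$ are mirror images. For $t\ne0$ their even parts do not vanish, so they are not symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\mu(t)$ is constant near $0$, then $\Omega_{\mu_0}$ carries infinitely many solutions and we are done. Otherwise choose a small $t\ne0$ with $\mu'(t)\ne0$. At $(\pm t,\mu(t))$ we have $\partial_t(tr)=-t\,r_\mu\,\mu'(t)\ne0$. So the full linearizations at these two solutions are invertible.

Let now $a$ denote the wall angle of $\Omega_{\mu(t)}$, and let $\cF$ be given by \eqref{F} for this channel, with $\Gamma=2\alpha e^\rho$. It differs from $\mathcal R$ only by isomorphisms. Hence $\cF$ has two distinct zeros $\Psi_\infty+\varphi^\pm$ at which $D\cF$ is invertible.

For large $T$ and $\sigma\in\{+,-\}^N$ put
\[
a_T(s)=\sum_{j=1}^Na(s-jT),\qquad\psi_\sigma=\Psi_\infty+\sum_{j=1}^N\varphi^{\sigma_j}(s-jT,y).
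\]
The translates of $a$ have disjoint supports, so $a_T$ defines a channel \eqref{Omega} with the same bound on the slope. Let $\cF_T$ be the corresponding map \eqref{F}. By \eqref{rho}, it is built from $\rho_T=\sum_j\rho(s-jT,y)$.

The functions $\rho$ and $\varphi^\pm$ decay exponentially with all derivatives. Therefore $\|\cF_T(\psi_\sigma)\|_{X'}\to0$ as $T\to\infty$. Moreover, on every interval of length $T/2$, the coefficients of $D\cF_T(\psi_\sigma)$ differ by $o(1)$ from those of a translate of $D\cF(\Psi_\infty+\varphi^+)$ or $D\cF(\Psi_\infty+\varphi^-)$. By Lemma \ref{glue}, $D\cF_T(\psi_\sigma)$ has a uniformly bounded inverse.

The quadratic part of $\cF_T$ is uniformly bounded. So the contraction principle gives a zero of $\cF_T$ at distance $o(1)$ from each $\psi_\sigma$. The mutual distances of the $\psi_\sigma$ stay bounded below. For large $T$ we thus obtain $2^N$ distinct solutions. By Lemma \ref{reg}, they are smooth and satisfy \eqref{decay}.
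\end{proof}

\end{document}
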